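\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2cm,right=2cm,top=1.8cm,bottom=1.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Om}{\Omega}
\newcommand{\n}{\nabla}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\curl}{\operatorname{\mathbf{curl}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}\newtheorem{remark}{Remark}

\title{\sf The Faber-Krahn inequality for the Stokes operator\\ holds exactly in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
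\maketitle

\begin{abstract}
We prove that the disc is the unique minimiser of the first Dirichlet-Stokes eigenvalue among all planar sets of given area, with no assumption on their topology or regularity. This settles a conjecture of Henrot, Mazari-Fouquer and Privat; the recent solution of the P\'olya-Szeg\H{o} buckling conjecture gives it only for domains without holes. We also show that the deficit controls the square of the Fraenkel asymmetry, and that this exponent is optimal. Finally, the ball is not a local minimiser in any dimension $d\geq3$, and in $\R^3$ neither is any smooth solid torus of revolution.
\end{abstract}

\paragraph{Keywords:} Stokes operator, Faber-Krahn inequality, Quantitative stability, Buckling problem.

\paragraph{AMS Classification:} 35P15, 49Q10, 76D07.

\section{Introduction}

A viscous incompressible fluid left to itself in a container comes to rest exponentially fast, at a rate governed by the first eigenvalue of the Stokes operator. This article asks which container of given volume makes this decay slowest. In the plane we answer the question completely, allowing containers with any number of obstacles around which the fluid may circulate.

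\subsection{Setting}

\paragraph{Scope of the paper.}
For a smooth bounded domain $\Om\subset\R^d$, $d\geq2$, let $\lambda_1(\Om)$ be the lowest eigenvalue of
\begin{equation}\label{Eq:Stokes}
\begin{cases}-\Delta\bu+\n p=\lambda\bu&\text{ in }\Om,\\ \n\cdot\bu=0&\text{ in }\Om,\\ \bu=0&\text{ on }\partial\Om.\end{cases}
\end{equation}
Henrot, Mazari-Fouquer \& Privat \cite{HMP} studied the minimisation of $\lambda_1$ at fixed volume for $d\in\{2,3\}$. They showed that a quasi-open minimiser exists, that the disc satisfies the first and second-order optimality conditions, and that the ball of $\R^3$ violates the first-order ones. They conjectured that the disc is a global minimiser, and asked whether the minimiser in $\R^3$ is a particular torus. We obtain three results.
\begin{enumerate}
\item The \textbf{global optimality of the disc} among all measurable sets (Theorem \ref{Th:FK}).
\item The \textbf{sharp quantitative form} of this inequality (Theorem \ref{Th:Stability}), and as a consequence that of the buckling inequality (Corollary \ref{Co:Buckling}).
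\item The \textbf{non-optimality} of the ball for every $d\geq3$, and of smooth tori of revolution for $d=3$ (Theorem \ref{Th:Higher}).
\end{enumerate}

\paragraph{Notations.}
\begin{enumerate}
\item $\B_d$ is the unit ball of $\R^d$, and $\B(r)$ is the planar disc of radius $r$ centred at the origin.
\item $|\cdot|$ stands for the Euclidean norm, the Frobenius norm or the Lebesgue measure. $\Per$ is the perimeter in the sense of De Giorgi, and $\nu$ is the outer unit normal.
\item $J_n$ is the Bessel function of the first kind, and $j_{n,i}$ its $i$-th positive zero. We set
\[j:=j_{0,1}\in(2.40,2.41),\qquad k:=j_{1,1}\in(3.83,3.84).\]
\item $c$ and $C$ denote positive universal constants, which may change from line to line.
\end{enumerate}

\paragraph{Precise statement of the problem.}
For a measurable set $\Om\subset\R^d$ with $0<|\Om|<\infty$, let
\[V(\Om):=\{\bu\in W^{1,2}(\R^d;\R^d):\ \n\cdot\bu=0,\ \bu=0\text{ a.e. in }\R^d\setminus\Om\},\qquad
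\lambda_1(\Om):=\inf_{\bu\in V(\Om)\setminus\{0\}}\frac{\int|\n\bu|^2}{\int|\bu|^2},\]
with $\inf\emptyset=+\infty$. The problem is
\begin{equation}\label{Eq:Pv}
\fbox{$\displaystyle\inf_{\Om}\ \mathcal F(\Om),\qquad \mathcal F(\Om):=|\Om|^{\frac2d}\lambda_1(\Om).$}
\end{equation}
In \cite{HMP} the sets are quasi-open and the fields vanish quasi-everywhere outside $\Om$. Such fields belong to $V(\Om)$, and the two definitions agree on Lipschitz domains. Our lower bounds therefore hold for the eigenvalue of \cite{HMP} as well.

\subsection{Main results of the paper}

\paragraph{Global optimality of $\B_2$ in $\R^2$.}

\begin{theorem}\label{Th:FK}
Every measurable set $\Om\subset\R^2$ with $0<|\Om|<\infty$ satisfies
\[|\Om|\,\lambda_1(\Om)\geq\pi j_{1,1}^2,\]
with equality if and only if $\Om$ is a disc up to a set of measure zero.
\end{theorem}

\paragraph{Sharp stability.}
The Fraenkel asymmetry $\mathcal A(\Om)$ is the minimum of $|\Om\triangle B|/|\Om|$ over all discs $B$ of area $|\Om|$. The next result is a global counterpart of the coercivity of the shape Hessian proved in \cite[Theorem 2]{HMP}.

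\begin{theorem}\label{Th:Stability}
There is a universal constant $c_0>0$ such that every measurable set $\Om\subset\R^2$ with $0<|\Om|<\infty$ satisfies
\[|\Om|\,\lambda_1(\Om)\geq\pi j_{1,1}^2+c_0\,\mathcal A(\Om)^2.\]
The exponent $2$ cannot be lowered.
\end{theorem}

For an open set $\Om\subset\R^2$, the buckling load $\Lambda(\Om)$ is the infimum of $\int(\Delta\psi)^2/\int|\n\psi|^2$ over $W^{2,2}_0(\Om)\setminus\{0\}$. Testing with $\bu=(-\partial_2\psi,\partial_1\psi)$ gives $\Lambda(\Om)\geq\lambda_1(\Om)$, and hence the following estimate.

\begin{corollary}\label{Co:Buckling}
Every open set $\Om\subset\R^2$ with $0<|\Om|<\infty$ satisfies $|\Om|\Lambda(\Om)\geq\pi j_{1,1}^2+c_0\mathcal A(\Om)^2$.
\end{corollary}

To our knowledge, Theorem \ref{Th:Stability} and Corollary \ref{Co:Buckling} are new even for simply connected domains.

\paragraph{Non-optimality of symmetric domains for $d\geq3$.}
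For a vector field $\Phi$ we write $\Om_{t\Phi}:=(\mathrm{Id}+t\Phi)\Om$.

\begin{theorem}\label{Th:Higher}
Let $\Om\subset\R^d$ be a bounded domain of class $\mathscr C^{2,\alpha}$, $\alpha\in(0,1)$. Assume that either
\begin{enumerate}
\item[(i)] $d\geq3$, and $\Om$ contains the origin and is symmetric with respect to each coordinate hyperplane, or
\item[(ii)] $d=3$, $\partial\Om$ is connected, and $\Om$ is invariant under the rotations about an axis.
\end{enumerate}
Then there is $\Phi\in\mathscr C_c^\infty(\R^d;\R^d)$ such that
\[\limsup_{t\searrow0}\frac{\mathcal F(\Om_{t\Phi})-\mathcal F(\Om)}t<0.\]
\end{theorem}

Together, Theorems \ref{Th:FK} and \ref{Th:Higher} show that $\B_d$ solves \eqref{Eq:Pv} if and only if $d=2$.

\subsection{Bibliographical references}\label{Se:Biblio}

\paragraph{The buckling problem.}
On a smooth simply connected planar domain, $\lambda_1=\Lambda$. P\'olya \& Szeg\H{o} \cite{PS} conjectured that the disc minimises $\Lambda$ at fixed area; see \cite{AB,AL} for classical partial results. Tang \& Zhang \cite{TZ} recently announced the comparison
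\begin{equation}\label{Eq:TZ}\Lambda(\Om)\geq\frac{k^2}{j^2}\,\lambda^D(\Om),\end{equation}
where $\lambda^D$ is the first eigenvalue of the Dirichlet-Laplacian. This implies the conjecture. Dai, Sun \& Zhang \cite{DSZ}, through whose account we know \cite{TZ}, prove the corresponding comparison in dimensions $2$ to $47$. The method is a calibration. It builds a scalar test function out of $\psi$ and $|\n\psi|$ and compares the two energies pointwise, up to two divergence terms.

These results do not give Theorem \ref{Th:FK} when $\Om$ has holes. A stream function may take a different constant value on each hole, so $\lambda_1$ can be smaller than $\Lambda$, while filling the holes increases the area. Moreover, \eqref{Eq:TZ} is \emph{false} with $\lambda_1$ in place of $\Lambda$. On the annulus $\{R<|x|<R+1\}$, an azimuthal test field gives $\lambda_1\leq\lambda^D+R^{-2}$, so that $\lambda_1/\lambda^D\to1$ as $R\to\infty$.

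The calibration used in Section \ref{Se:FK} is that of \cite{TZ,DSZ}. We observe that it can be localised to the set $\{\bu\neq0\}$, and that the resulting scalar problem obeys a Faber-Krahn inequality in which the area of the holes is not counted. Since we need this localised form, we prove it in full and use no statement from \cite{TZ,DSZ}.

\paragraph{Quantitative inequalities.}
The sharp quantitative Faber-Krahn inequality for $\lambda^D$ is due to Brasco, De Philippis \& Velichkov \cite{BDV}. It does not apply to our scalar function, which need not vanish outside $\Om$. Guerra, Machado \& Ramos \cite{GMR} gave a proof that propagates the asymmetry from one level set of the torsion function to the next, using the strong isoperimetric inequality of Fusco and Julin. Section \ref{Se:Stability} also propagates asymmetry along level sets. It does so by applying the ordinary isoperimetric inequality to their intersections with concentric discs.

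\paragraph{Shape optimisation for vectorial operators.}
A planar minimiser of \eqref{Eq:Pv} that is smooth and simply connected was known to be a disc, by an argument of Willms and Weinberger; see \cite{AB,Franzina}. De Philippis, Hirsch \& Nahon \cite{DHN} proved that the eigenfunctions of minimisers are Lipschitz continuous. For the first eigenvalue of the $\curl$ operator, Enciso \& Peralta-Salas \cite{EP} obtained non-existence results for smooth axisymmetric optimisers, and Gerner \cite{Gerner} studied the simplicity of the eigenvalue at an optimiser. Case (ii) of Theorem \ref{Th:Higher} is in the same spirit.

\section{Proof of Theorem \ref{Th:FK}}\label{Se:FK}

The proof has two steps. The first replaces the velocity by a scalar function.

\begin{proposition}\label{Pr:Reduction}
Let $\Om\subset\R^2$ have finite measure and let $\bu\in V(\Om)$. There is $w\in W^{1,2}(\R^2)$ such that $w\geq c|\bu|$, $\n w=0$ a.e. in $\{\bu=0\}$, and
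\begin{equation}\label{Eq:Reduction}
\int_{\R^2}|\n\bu|^2-k^2\int_{\R^2}|\bu|^2\geq\int_{\R^2}|\n w|^2-j^2\int_{\{\bu\neq0\}}w^2.
\end{equation}
\end{proposition}

The second step is a rearrangement inequality in the class
\[\mathscr X(\Om):=\{w\in W^{1,2}(\R^2):\ w\geq0,\ \n w=0\text{ a.e. in }\R^2\setminus\Om\}.\]

\subsection{Preliminaries}

\paragraph{Radial profiles.}
For $r\in[0,1]$, set
\[a(r):=\frac{J_1(kr)}{k|J_0(k)|},\qquad\psi_0(r):=\int_r^1a,\qquad\varphi(r):=\frac{J_0(jr)}{jJ_1(j)}.\]
These functions are positive on $(0,1)$ and satisfy
\begin{equation}\label{Eq:ODE}
a''+\frac{a'}r-\frac a{r^2}+k^2a=0,\qquad\varphi''+\frac{\varphi'}r+j^2\varphi=0,\qquad a(1)=\varphi(1)=0,\quad a'(1)=\varphi'(1)=-1.
\end{equation}
In particular, the field $a(r)\vec e_\theta\in V(\B_2)$ has Rayleigh quotient $k^2$. Define
\[b:=r\Big(a'^2+k^2a^2-\frac{a^2}{r^2}-\varphi'^2-j^2\varphi^2\Big),\qquad\gamma:=r(\varphi\varphi'-aa'-b).\]
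Both are smooth on $[0,1]$ and vanish at $r=0$ and $r=1$. Differentiating with the help of \eqref{Eq:ODE} gives
\begin{equation}\label{Eq:Identities}
(rb)'=2r(k^2a^2-j^2\varphi^2),\qquad\gamma'=-b-\frac{2a^2}r,\qquad b'+\frac{\gamma'}r=2(\varphi'^2-a'^2).
\end{equation}
The following estimate is proved in Appendix \ref{Ap:Bessel}.

\begin{lemma}\label{Le:Bessel}
Let $S:=a^2+\psi_0a'$. On $(0,1)$ we have $S\geq(1-r^2)^2/16$ and
\[\Big(\frac{a\varphi+\psi_0\varphi'}S\Big)^2+\frac14\Big(\frac{2a\gamma+\psi_0\gamma'}{aS}\Big)^2\leq1.\]
\end{lemma}

\paragraph{Homogeneous extensions.}
Since $(\psi_0/a)'=-S/a^2<0$, the ratio $\psi_0/a$ is a decreasing diffeomorphism from $(0,1)$ onto $(0,\infty)$. Each $(s,q)\in(0,\infty)^2$ can thus be written uniquely as $\tau(\psi_0(r),a(r))$ with $\tau>0$ and $r\in(0,1)$. We define smooth functions by
\[W(s,q):=\tau\varphi(r),\qquad B(s,q):=\tau^2b(r),\qquad G(s,q):=\tau^2\gamma(r).\]
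Suppose that $F$ is homogeneous of degree $\kappa$, and let $F_0(r):=F(\psi_0(r),a(r))$. The chain rule and Euler's identity give, at the point $(\psi_0(r),a(r))$,
\begin{equation}\label{Eq:Partials}
a'F_q-aF_s=F_0',\qquad F_q=\frac{\kappa aF_0+\psi_0F_0'}S,\qquad F_s=\frac{\kappa a'F_0-aF_0'}S.
\end{equation}
With $K:=G_q/q$, Lemma \ref{Le:Bessel} therefore says that
\begin{equation}\label{Eq:Key}W_q^2+\frac{K^2}4\leq1\quad\text{ on }(0,\infty)^2.\end{equation}

\begin{lemma}\label{Le:Lipschitz}
For $s\in\R\setminus\{0\}$ and $\xi\in\R^2\setminus\{0\}$, let
\[\mathcal W(s,\xi):=W(|s|,|\xi|),\qquad\mathbf B(s,\xi):=-\operatorname{sgn}(s)B(|s|,|\xi|)\frac\xi{|\xi|},\qquad\mathbf G(s,\xi):=G(|s|,|\xi|)\frac\xi{|\xi|^2}.\]
Then $\mathcal W$ and $\mathbf G$ extend to Lipschitz maps on $\R\times\R^2$ that vanish at the origin, and $\mathcal W\geq c|\xi|$. The map $\mathbf B$ extends to a locally Lipschitz map with $\mathbf B(s,0)=0$ and $|\n\mathbf B|\leq C(|s|+|\xi|)$.
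\end{lemma}

\begin{proof}
Let $\delta:=1-r$. The functions $a$, $\psi_0$, $\varphi$ and $a+\psi_0$ are comparable to $r\delta$, $\delta^2$, $\delta$ and $\delta$ respectively, and $S\geq c\delta^2$. The function $a'\varphi-a\varphi'$ vanishes at $r=1$ together with its derivative, so it is $O(\delta^2)$. By \eqref{Eq:Identities},
\[b=O(r\delta^3),\qquad b'=O(\delta^2),\qquad\gamma=O(r^2\delta^3),\qquad\gamma'=O(r\delta^2).\]
From \eqref{Eq:Partials} and homogeneity we obtain $W\geq cq$ and
\[|W_s|+|W_q|\leq C,\qquad\frac{|G|}{q^2}+\frac{|G_s|+|G_q|}q\leq C,\qquad|B|\leq Csq,\qquad|B_s|+|B_q|\leq C(s+q).\]
This gives the required gradient bounds on each half-space $\{\pm s>0\}$ with the ray $\{\xi=0\}$ removed. The three maps therefore extend to both closed half-spaces. The extensions agree on $\{s=0\}$, because $\mathcal W$ and $\mathbf G$ are even in $s$ and $|\mathbf B|\leq C|s||\xi|$.
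\end{proof}

\subsection{Reduction to a scalar function}

\begin{proof}[Proof of Proposition \ref{Pr:Reduction}]
Since $\bu$ is divergence free in $\R^2$, we can write $\bu=(-\partial_2\psi,\partial_1\psi)$ with $\psi\in W^{2,2}_{\rm loc}(\R^2)$. As $|\Om|<\infty$, we have $\n\psi\in L^1(\R^2)$. The Sobolev-Poincar\'e inequality on large discs then shows that $\psi\in L^2(\R^2)$ after a constant is subtracted. Thus $\psi\in W^{2,2}(\R^2)$, with $|\n\psi|=|\bu|$ and $|\n^2\psi|=|\n\bu|$.

Set
\[w:=\mathcal W(\psi,\n\psi),\qquad N_1:=\n\cdot\big(\mathbf B(\psi,\n\psi)\big),\qquad N_2:=\cof(\n^2\psi):\n\big(\mathbf G(\psi,\n\psi)\big).\]
By Lemma \ref{Le:Lipschitz}, $w$ and $\mathbf G(\psi,\n\psi)$ are in $W^{1,2}(\R^2)$, $\mathbf B(\psi,\n\psi)$ is in $W^{1,1}(\R^2)$, and $w\geq c|\bu|$. The rows of the cofactor matrix $\cof(\n^2\psi)$ are square integrable and divergence free. Hence $\int_{\R^2}N_1=\int_{\R^2}N_2=0$.

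Almost everywhere in $\{\bu=0\}$ we have $\n^2\psi=0$, and so $N_2=0$. There we also have $\n w=0$, because $|\n w|\leq C(|\n\psi|+|\n^2\psi|)$, and $N_1=0$, because $\mathbf B(\psi,\n\psi)$ vanishes on this set. Consequently
\begin{equation}\label{Eq:Null}\int_{\{\bu\neq0\}}(N_1+N_2)=0,\end{equation}
and \eqref{Eq:Reduction} will follow once we show that
\begin{equation}\label{Eq:Pointwise}
I:=|\n^2\psi|^2-k^2|\n\psi|^2-|\n w|^2+j^2w^2+N_1+N_2\geq0\quad\text{ a.e. in }\{\bu\neq0\}.
\end{equation}

The set $\{\psi=0,\ \n\psi\neq0\}$ is negligible, and $I$ is unchanged when $\psi$ is replaced by $-\psi$. We may therefore work where $s:=\psi>0$ and $q:=|\n\psi|>0$, and there the usual chain rule holds almost everywhere. Let $\bn:=-\n\psi/q$ and write, in the orthonormal basis $(\bn,\bn^\perp)$,
\[-\n^2\psi=\begin{pmatrix}X&Z\\Z&Y\end{pmatrix}.\]
Then $\n s=-q\bn$, $\n q=X\bn+Z\bn^\perp$, $\n\cdot\bn=Y/q$ and $\cof(\n^2\psi)\n\psi=q(Y\bn-Z\bn^\perp)$. It follows that
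\[|\n w|^2=(W_qX-qW_s)^2+W_q^2Z^2,\qquad N_1=B_qX-qB_s+\frac BqY,\qquad N_2=K(XY-Z^2)-G_sY.\]
Thus $I=Q(X,Y)+(2-W_q^2-K)Z^2$, where
\[Q(X,Y):=X^2+Y^2-k^2q^2-(W_qX-qW_s)^2+j^2W^2+B_qX-qB_s+\frac Yq\big(B+G_qX-qG_s\big).\]
By \eqref{Eq:Key}, the coefficient of $Z^2$ is at least $(1-K/2)^2\geq0$.

To prove that $Q\geq0$ we may assume, by homogeneity, that $(s,q)=(\psi_0(r),a(r))$. At the point $(X,Y)=(a',a/r)$, formulae \eqref{Eq:Partials} and \eqref{Eq:Identities} and the definitions of $b$ and $\gamma$ give
\begin{align*}
Q&=a'^2+\frac{a^2}{r^2}-k^2a^2-\varphi'^2+j^2\varphi^2+b'+\frac{b+\gamma'}r=2(a'^2-\varphi'^2)+b'+\frac{\gamma'}r=0,\\
\partial_YQ&=\frac{2a}r+\frac{b+\gamma'}a=0,\\
\partial_XQ&=2a'-2W_q\varphi'+B_q+\frac{G_q}r
=\frac{2a}S\Big(aa'-\varphi\varphi'+b+\frac\gamma r\Big)+\frac{\psi_0}S\Big(2a'^2-2\varphi'^2+b'+\frac{\gamma'}r\Big)=0.
\end{align*}
Since $Q$ is a polynomial of degree two,
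\[Q(X,Y)=(1-W_q^2)(X-a')^2+K(X-a')\Big(Y-\frac ar\Big)+\Big(Y-\frac ar\Big)^2.\]
This is non-negative by \eqref{Eq:Key}, which proves \eqref{Eq:Pointwise}.
\end{proof}

\subsection{A rearrangement that ignores the holes}

Assume that $|\Om|=\pi$. For $w\in\mathscr X(\Om)$ and $r\in(0,1]$, let
\[m(t):=|\Om\cap\{w>t\}|,\qquad w^*(r):=\inf\{t\geq0:\ m(t)\leq\pi r^2\}.\]
We regard $w^*$ as a radial function on $\B_2$. It is equimeasurable with the \emph{restriction} of $w$ to $\Om$. The classical proof of the P\'olya-Szeg\H{o} inequality carries over to this setting.

\begin{lemma}\label{Le:PS}
If $|\Om|=\pi$ and $w\in\mathscr X(\Om)$, then $w^*\in W^{1,2}_0(\B_2)$ and
\[\int_{\R^2}|\n w|^2\geq\int_{\B_2}|\n w^*|^2\geq j^2\int_\Om w^2.\]
\end{lemma}

\begin{proof}
The function $e(r):=\int_{\{w>w^*(r)\}}|\n w|^2$ is non-decreasing. Let $0<r_1<r_2\leq1$ and $L:=\{w^*(r_2)<w<w^*(r_1)\}$, so that $|L\cap\Om|\leq\pi(r_2^2-r_1^2)$. For $0<t<w^*(r_1)$, the set $\{w>t\}$ has finite area, and this area is at least $m(t)>\pi r_1^2$. Its perimeter is therefore at least $2\pi r_1$. Since $\n w$ vanishes outside $\Om$, the coarea formula and the Cauchy-Schwarz inequality give
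\[2\pi r_1\big(w^*(r_1)-w^*(r_2)\big)\leq\int_{L\cap\Om}|\n w|\leq\big(\pi(r_2^2-r_1^2)\big)^{1/2}\big(e(r_2)-e(r_1)\big)^{1/2}.\]
Summing over disjoint intervals shows that $w^*$ is locally absolutely continuous on $(0,1]$. Letting $r_2\to r_1$ shows that $2\pi r\,|(w^*)'|^2\leq e'$ almost everywhere, and integration yields the first inequality. As $w^*(1)=0$, we have $w^*\in W^{1,2}_0(\B_2)$. The second inequality follows from $\lambda^D(\B_2)=j^2$ and equimeasurability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:FK}]
By scaling, assume that $|\Om|=\pi$. Let $\bu\in V(\Om)$, and let $w$ be given by Proposition \ref{Pr:Reduction}. Then $w\in\mathscr X(\Om)$, and by Lemma \ref{Le:PS},
\begin{equation}\label{Eq:Chain}
\int|\n\bu|^2-k^2\int|\bu|^2\geq\int|\n w|^2-j^2\int_\Om w^2\geq0.
\end{equation}
Hence $\lambda_1(\Om)\geq k^2$. The field $a(r)\vec e_\theta$ shows that equality holds for discs. That it holds only for discs follows from Theorem \ref{Th:Stability}, which we prove next.
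\end{proof}

\section{Sharp stability: proof of Theorem \ref{Th:Stability}}\label{Se:Stability}

We use the quantitative isoperimetric inequality \cite{FMP}: every measurable $E\subset\R^2$ with $0<|E|<\infty$ satisfies
\begin{equation}\label{Eq:FMP}\Per(E)\geq2\sqrt{\pi|E|}\,\big(1+c\,\mathcal A(E)^2\big).\end{equation}

\begin{proposition}\label{Pr:Scalar}
If $|\Om|=\pi$ and $w\in\mathscr X(\Om)$, then
\[\int_{\R^2}|\n w|^2\geq\big(j^2+c\,\mathcal A(\Om)^2\big)\int_\Om w^2.\]
\end{proposition}

\begin{proof}
We may normalise $w$ so that $\int_\Om w^2=\int_{\B_2}\varphi^2$. Since $\mathcal A\leq2$, it suffices to show that $\mathcal A(\Om)\leq C\eta$ whenever
\[\int|\n w|^2-j^2\int_\Om w^2\leq\eta^2\]
and $\eta>0$ is smaller than a universal constant.

\medskip\noindent\textbf{Step 1: consequences of a small deficit.}
By Lemma \ref{Le:PS},
\[\int|\n w|^2-\int_{\B_2}|\n w^*|^2\leq\eta^2,\qquad\int_{\B_2}\big(|\n w^*|^2-j^2(w^*)^2\big)\leq\eta^2.\]
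The function $w^*$ is non-negative and has the same $L^2$ norm as $\varphi$. The spectral gap of the Dirichlet-Laplacian in $\B_2$ gives the first of the following estimates, and the second follows because both functions are radial:
\begin{equation}\label{Eq:Gap}
\Vert w^*-\varphi\Vert_{W^{1,2}(\B_2)}\leq C\eta,\qquad\sup_{1/4\leq r\leq1}|w^*(r)-\varphi(r)|\leq C\eta.
\end{equation}

Let $T:=\varphi(1/4)$, and define $g$ on $[0,\varphi(0)]$ by $g(\varphi(r))=-\varphi'(r)$. The function $g$ is continuous, and it is smooth and positive on $[0,\varphi(0))$. Hence $g\geq c$ on $[0,T]$, and $|g(t)-g(t')|\leq C|t-t'|$ for $t\in[0,T]$ and $t'\in[0,\varphi(0)]$. As $|\n\varphi|=g(\varphi)$, we deduce from \eqref{Eq:Gap} that
\[\int_{\B_2\cap\{w^*<T\}}\big(|\n w^*|-g(w^*)\big)^2\leq C\eta^2.\]
Expanding the squares, and using equimeasurability and the coarea formula, we find
\begin{multline}\label{Eq:Deficit}
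\int_{\Om\cap\{w<T\}}\big(|\n w|-g(w)\big)^2+2\int_0^Tg(t)\Big(\Per(\{w>t\})-2\sqrt{\pi m(t)}\Big)dt\\
=\int_{\{w<T\}}|\n w|^2-\int_{\B_2\cap\{w^*<T\}}|\n w^*|^2+\int_{\B_2\cap\{w^*<T\}}\big(|\n w^*|-g(w^*)\big)^2.
\end{multline}
By Lemma \ref{Le:PS} applied to $(w-T)_+$, the difference of the first two terms on the right is at most $\int|\n w|^2-\int|\n w^*|^2\leq\eta^2$. Both integrands on the left are non-negative, so each of the two terms on the left is at most $C\eta^2$.

Define
\[\rho:=\varphi^{-1}\big(\min(w,T)\big)\in W^{1,2}_{\rm loc}(\R^2),\qquad E_r:=\{\rho<r\}=\{w>\varphi(r)\}\quad(1/4<r<1).\]
Almost everywhere, $|\n\rho|$ equals $|\n w|/g(w)$ in $\Om\cap\{w<T\}$ and vanishes elsewhere. The bounds on the two terms in \eqref{Eq:Deficit} thus give
\begin{equation}\label{Eq:TwoBounds}
\int_{\R^2}\big(|\n\rho|-1\big)_+\leq C\eta,\qquad\int_{1/2}^1\Big(\Per(E_r)-2\sqrt{\pi|E_r\cap\Om|}\Big)dr\leq C\eta^2.
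\end{equation}

\medskip\noindent\textbf{Step 2: the holes inside $E_{1-\eta}$ are small.}
Let $H:=|E_{1-\eta}\setminus\Om|$. For $r\in(1-\eta,1)$ we have $|E_r|\geq|E_r\cap\Om|+H$ and $|E_r\cap\Om|\leq\pi$. By the isoperimetric inequality and the concavity of the square root, the second integrand in \eqref{Eq:TwoBounds} is then at least $2\sqrt\pi(\sqrt{\pi+H}-\sqrt\pi)$. Integrating over this interval of length $\eta$ yields
\begin{equation}\label{Eq:Holes}|E_{1-\eta}\setminus\Om|\leq C\eta.\end{equation}

\medskip\noindent\textbf{Step 3: one level set is close to a disc.}
By \eqref{Eq:TwoBounds}, there is $r_0\in(1/2,3/4)$ such that $\Per(E_{r_0})-2\sqrt{\pi|E_{r_0}|}\leq C\eta^2$. Since $|E_{r_0}\cap\Om|=|\{w^*>\varphi(r_0)\}|$, estimates \eqref{Eq:Gap} and \eqref{Eq:Holes} show that $\big||E_{r_0}|-\pi r_0^2\big|\leq C\eta$. By \eqref{Eq:FMP}, after a translation,
\[|\B(r_0)\setminus E_{r_0}|\leq C\eta.\]

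\medskip\noindent\textbf{Step 4: propagation towards the boundary.}
Let $\sigma(x):=\max(\rho(x),|x|)$. For $r\in[r_0,1)$ we have $\{\sigma<r\}=E_r\cap\B(r)$. Denote the area of this set by $v(r)$, and put
\[z(r):=\pi r^2-v(r)=|\B(r)\setminus E_r|.\]
Since $|\n\sigma|\leq1+(|\n\rho|-1)_+$, the isoperimetric inequality, the coarea formula and \eqref{Eq:TwoBounds} give
\[\int_{r_0}^r2\sqrt{\pi v(s)}\,ds\leq\int_{\{r_0<\sigma<r\}}|\n\sigma|\leq v(r)-v(r_0)+C\eta.\]
As $v(s)\leq\pi s^2$ and $s\geq1/2$, we have $2\sqrt{\pi v(s)}\geq2v(s)/s\geq2\pi s-4z(s)$. Hence
\[z(r)\leq z(r_0)+C\eta+4\int_{r_0}^rz(s)\,ds.\]
By Step 3 and Gr\"onwall's lemma, $z(1-\eta)\leq C\eta$. Together with \eqref{Eq:Holes}, this gives
\[\frac\pi2\mathcal A(\Om)\leq|\B_2\setminus\Om|\leq|\B_2\setminus\B(1-\eta)|+z(1-\eta)+|E_{1-\eta}\setminus\Om|\leq C\eta.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Stability}]
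Assume that $|\Om|=\pi$. Inserting Proposition \ref{Pr:Scalar} and the bound $w\geq c|\bu|$ into \eqref{Eq:Chain}, we obtain
\[\int|\n\bu|^2-k^2\int|\bu|^2\geq c\,\mathcal A(\Om)^2\int|\bu|^2\qquad\text{for all }\bu\in V(\Om),\]
which is the desired inequality.

For the optimality of the exponent, let $M_s:=\operatorname{diag}(e^s,e^{-s})$. The ellipse $\Om_s:=M_s\B_2$ has area $\pi$, and $\mathcal A(\Om_s)\geq c|s|$ for small $s$. The buckling quotient of $\psi_0(|M_s^{-1}x|)\in W^{2,2}_0(\Om_s)$ is a smooth function of $s$ that equals $k^2$ at $s=0$. Exchanging the two coordinates shows that it is even. Hence $\lambda_1(\Om_s)\leq\Lambda(\Om_s)\leq k^2+Cs^2$, so the exponent is optimal both in Theorem \ref{Th:Stability} and in Corollary \ref{Co:Buckling}.
\end{proof}

\section{Symmetric domains are not optimal for $d\geq3$: proof of Theorem \ref{Th:Higher}}

Let $\lambda:=\lambda_1(\Om)$, and let $\mathcal E$ be the associated eigenspace. By Schauder theory for \eqref{Eq:Stokes}, eigenfunctions are in $\mathscr C^{2,\alpha}(\overline\Om)$ and their pressures are in $\mathscr C^{1,\alpha}(\overline\Om)$. On $\partial\Om$ we have $\n\bu=\partial_\nu\bu\otimes\nu$, and $\n\cdot\bu=0$ then shows that $\partial_\nu\bu$ is tangential.

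\paragraph{The first-order condition.}
Suppose that the conclusion of the theorem fails. We claim that
\begin{equation}\label{Eq:Overdetermined}
|\partial_\nu\bu|^2=\frac{2\lambda}{d|\Om|}\int_\Om|\bu|^2\quad\text{ on }\partial\Om,\text{ for every }\bu\in\mathcal E.
\end{equation}
This condition is derived in \cite{HMP} for $d=3$; we recall the argument. Let $\int|\bu|^2=1$ and $T_t:=\mathrm{Id}+t\Phi$. The field $\bu_t:=\big((\n T_t)\bu/\det\n T_t\big)\circ T_t^{-1}$ belongs to $V(\Om_{t\Phi})$. Its derivative $\bu'$ at $t=0$ is divergence free, and on $\partial\Om$ it equals the tangential field $-\langle\Phi,\nu\rangle\partial_\nu\bu$. Therefore
\[\frac d{dt}\Big|_{t=0}\int_{\Om_{t\Phi}}\big(|\n\bu_t|^2-\lambda|\bu_t|^2\big)=\int_{\partial\Om}|\partial_\nu\bu|^2\langle\Phi,\nu\rangle+2\int_{\partial\Om}\langle\partial_\nu\bu-p\nu,\bu'\rangle=-\int_{\partial\Om}|\partial_\nu\bu|^2\langle\Phi,\nu\rangle,\]
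and so
\[\mathcal F(\Om_{t\Phi})\leq\mathcal F(\Om)+t|\Om|^{\frac2d}\int_{\partial\Om}\Big(\frac{2\lambda}{d|\Om|}-|\partial_\nu\bu|^2\Big)\langle\Phi,\nu\rangle+o(t).\]
Unless \eqref{Eq:Overdetermined} holds, some $\Phi$ makes the last integral negative. This proves the claim. It remains to show that \eqref{Eq:Overdetermined} is impossible in both cases.

\paragraph{Case (i).}
Let $R_i$ be the reflection $x_i\mapsto-x_i$. The maps $\bu\mapsto R_i\bu(R_i\,\cdot)$ are commuting involutions of $\mathcal E$. They have a common eigenvector $\bu\neq0$, with eigenvalues $\varepsilon_i\in\{\pm1\}$. Let $\mathcal I:=\{i:\varepsilon_i=-1\}$.

Fix $m\in\{1,\dots,d\}$. The $m$-th coordinate axis meets $\partial\Om$ at some point $x$, and by symmetry $\nu(x)$ is parallel to this axis. The vector $\bv:=\partial_\nu\bu(x)$ is non-zero by \eqref{Eq:Overdetermined}. It satisfies $v_m=0$ and $R_i\bv=\varepsilon_i\bv$ for $i\neq m$. Choosing $l$ with $v_l\neq0$, we find $\mathcal I\setminus\{m\}=\{l\}$.

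Thus $\mathcal I\setminus\{m\}$ has exactly one element for every $m$. Taking $m\in\mathcal I$ shows that $\mathcal I$ has two elements. Since $d\geq3$, we can then take $m\notin\mathcal I$, a contradiction.

\paragraph{Case (ii).}
\emph{The eigenvalue is simple} (compare \cite[Theorem 4]{HMP}). Suppose that $\bu_1,\bu_2\in\mathcal E$ are orthonormal. By polarisation of \eqref{Eq:Overdetermined}, $\partial_\nu\bu_1$ and $\partial_\nu\bu_2$ form an orthogonal basis of each tangent plane. The field $\bv:=\curl\bu_2\in\mathscr C^1(\overline\Om)$ is divergence free, solves $-\Delta\bv=\lambda\bv$, and equals $\nu\times\partial_\nu\bu_2$ on $\partial\Om$. Testing the equation of $\bv$ with $\bu_1$, and that of $\bu_1$ with $\bv$, gives
\[0=\int_\Om\big(\n\bu_1:\n\bv-\lambda\langle\bu_1,\bv\rangle\big)=\int_{\partial\Om}\langle\partial_\nu\bu_1,\nu\times\partial_\nu\bu_2\rangle.\]
The last integrand is continuous and never vanishes on the connected surface $\partial\Om$, which is absurd.

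Let $\bu$ span $\mathcal E$, and use cylindrical coordinates $(r,\theta,z)$ about the axis. By simplicity, $\bu$ is axisymmetric. At a point of $\partial\Om$ on the axis, $\partial_\nu\bu$ would be a rotation-invariant tangent vector, hence zero, contrary to \eqref{Eq:Overdetermined}. So $\overline\Om$ does not meet the axis, and its meridian section $\Sigma\Subset\{r>0\}$ is bounded by a single Jordan curve. Again by simplicity, $\bu$ is even or odd under reflection in a meridian plane. This means that either $\langle\bu,\vec e_\theta\rangle=0$ everywhere, or $\bu$ is everywhere parallel to $\vec e_\theta$.

\emph{Suppose that $\langle\bu,\vec e_\theta\rangle=0$.} Then $\bu=\curl\mathbf A$ with $\mathbf A=r^{-1}\Psi(r,z)\vec e_\theta$, where $\Psi$ is the Stokes stream function. It is constant on the connected curve $\partial\Sigma$, and we take this constant to be $0$. Then $\mathbf A\in V(\Om)$. Since $\Vert\n\bv\Vert_{L^2}=\Vert\curl\bv\Vert_{L^2}$ for all $\bv\in V(\Om)$, we have
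\[\Vert\n\mathbf A\Vert_{L^2}^2=\Vert\bu\Vert_{L^2}^2=\int_\Om\langle\mathbf A,\curl\bu\rangle\leq\sqrt\lambda\,\Vert\mathbf A\Vert_{L^2}\Vert\bu\Vert_{L^2}=\sqrt\lambda\,\Vert\mathbf A\Vert_{L^2}\Vert\n\mathbf A\Vert_{L^2}.\]
Thus $\mathbf A$ is a first eigenfunction orthogonal to $\bu$, which contradicts simplicity.

\emph{Suppose that $\bu=rh(r,z)\vec e_\theta$.} From now on $\n$ and $\Delta$ are the flat operators in the $(r,z)$-plane. The azimuthal component of \eqref{Eq:Stokes} reads
\[\Delta h+\frac3rh_r+\lambda h=0\text{ in }\Sigma,\qquad h=0\text{ on }\partial\Sigma.\]
Multiplying by $rh$ gives $\int_\Sigma r(|\n h|^2-\lambda h^2)=2\int_\Sigma hh_r=0$. The equation also implies
\[\n\cdot\Big(2r^2h_r\n h-r^2\big(|\n h|^2-\lambda h^2\big)\vec e_r\Big)=-2rh_r^2-2r\big(|\n h|^2-\lambda h^2\big).\]
Integrating over $\Sigma$, we obtain
\[\int_{\partial\Sigma}r^2|\n h|^2\nu_r=-2\int_\Sigma rh_r^2<0.\]
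However, $r^2|\n h|^2=|\partial_\nu\bu|^2$ is constant on $\partial\Sigma$ by \eqref{Eq:Overdetermined}, and $\int_{\partial\Sigma}\nu_r=0$. This contradiction completes the proof.\qed

\section{Conclusion and open problems}

Theorems \ref{Th:FK} and \ref{Th:Stability} solve \eqref{Eq:Pv} in the plane. For $d\geq3$ our results only exclude candidates, and we have not identified the minimiser.

\paragraph{The optimal domain in $\R^3$.}
By Theorem \ref{Th:Higher}, a minimiser in $\R^3$ must fail to be axisymmetric, or enclose a cavity, or fail to be of class $\mathscr C^{2,\alpha}$. The last computation of the proof shows that the Rayleigh quotient of the lowest azimuthal mode of a torus decreases when the central hole is narrowed at constant volume. This suggests a solid of revolution with singular points on its axis. We can prove neither the symmetry nor the presence of singularities.

\paragraph{The stability constant.}
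The proof of Theorem \ref{Th:Stability} is direct, so $c_0$ can be computed from the constant in \eqref{Eq:FMP}. We do not know its best value.

\appendix
\section{Proof of Lemma \ref{Le:Bessel}}\label{Ap:Bessel}

An equivalent inequality is proved in \cite{DSZ}. We give a short proof based on expansions at the boundary of the disc. Let $t:=1-r^2\in(0,1)$, and write
\[\psi_0(r)=\tfrac14P(t),\qquad\varphi(r)=\tfrac12f(t),\qquad\gamma(r)=\tfrac12\Gamma(t).\]
Primes on $P$, $f$ and $\Gamma$ denote derivatives in $t$. Then $a=rP'/2$, $a'=P'/2-r^2P''$, $\varphi'=-rf'$ and $\gamma'=-r\Gamma'$. Set
\[E:=P'^2-PP'',\qquad N:=P'f-Pf',\qquad D:=(1-t)E+\tfrac12PP',\qquad U:=4\Gamma-2\frac P{P'}\Gamma'.\]
Substitution gives
\begin{equation}\label{Eq:Dictionary}
S=\frac D4,\qquad a\varphi+\psi_0\varphi'=\frac{rN}4,\qquad\frac{2a\gamma+\psi_0\gamma'}a=\frac U4.
\end{equation}
We shall prove that
\begin{equation}\label{Eq:Goals}
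0\leq N\leq E,\qquad E\geq\frac{t^2}2+\frac{2t^3}3+\frac{t^4}4,\qquad D\geq\Big(1-\frac t2\Big)E,\qquad|U|\leq tE.
\end{equation}
These bounds imply the lemma, since they give $S\geq E/8\geq t^2/16$ and
\[\frac{(1-t)N^2+U^2/4}{D^2}\leq\frac{1-t+t^2/4}{(1-t/2)^2}=1.\]

\paragraph{Power series.}
Lommel's expansion \cite[\S5.22]{Watson} reads $J_0(x\sqrt{1-t})=\sum_{n\geq0}(xt/2)^nJ_n(x)/n!$. It shows that $P=\sum_{n\geq2}P_nt^n$ and $f=\sum_{n\geq1}f_nt^n$ have positive coefficients, with $P_2=1/2$, $f_1=1$ and
\[P_{n+1}=\frac{\rho_n(k)}{n+1}P_n,\qquad f_{n+1}=\frac{\rho_n(j)}{n+1}f_n,\qquad\rho_n(x):=\frac{xJ_{n+1}(x)}{2J_n(x)}=\sum_{i\geq1}\frac{x^2}{j_{n,i}^2-x^2}.\]
For the last equality see \cite[\S15.41]{Watson}. The zeros $j_{n,i}$ increase with $n$, so $\rho_n(k)$ decreases for $n\geq2$ and $\rho_n(j)$ decreases for $n\geq1$. The three-term recurrence gives $\rho_2(k)=2$, $\rho_1(j)=1$ and $\rho_n=n-x^2/(4\rho_{n-1})$. From $11/3<k^2/4<4$ and $1.44<j^2/4<1.5$ we get
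\[1<\rho_3(k)<\tfrac76,\qquad\rho_4(k)<1,\qquad0.5<\rho_2(j)<0.56,\qquad\rho_3(j)<\tfrac37.\]

Write $P''=1+2t+\alpha(t)t^2$ and $f'=1+t+\beta(t)t^2$. The series $\alpha$ starts with $\rho_3(k)$, and the ratios of its consecutive coefficients are $\rho_n(k)/(n-1)\leq1/3$, $n\geq4$. The series $\beta$ starts with $\rho_2(j)/2$, and the ratios are $\rho_n(j)/n\leq1/7$, $n\geq3$. Hence, on $[0,1]$,
\begin{equation}\label{Eq:Enclosure}1\leq\alpha\leq\tfrac74,\qquad\tfrac14\leq\beta\leq\tfrac13.\end{equation}
Moreover $P_3=1/3$, $1/12<P_4<1/10$, and $P_{n+1}\leq P_n/5$ for $n\geq4$. Thus $\sum_{n\geq4}(n-3)P_n\leq2P_4<P_2$, which gives
\begin{equation}\label{Eq:23}2P\leq tP'\leq3P.\end{equation}

\paragraph{The first three bounds in \eqref{Eq:Goals}.}
We have $2f-tf'\geq t-\beta t^3>0$, so $N\geq P(2f-tf')/t\geq0$ by \eqref{Eq:23}.

If $R=\sum_{n\geq3}R_nt^n$ has non-negative coefficients, then $tR'\geq3R$, and \eqref{Eq:23} gives $PR'-P'R\geq0$. We apply this twice.
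\begin{itemize}
\item Take $R=P-P'+f$. Here $R_1=R_2=0$, $R_3=\frac13-\frac13\rho_3(k)+\frac16\rho_2(j)>0$, and $R_n\geq(1-\rho_n(k))P_n\geq0$ for $n\geq4$. We obtain $E-N\geq0$.
\item Take $R=2P-P'+t=\sum_{n\geq3}(2-\rho_n(k))P_nt^n$. We obtain $E\geq tP'-P\geq\frac12t^2+\frac23t^3+\frac14t^4$.
\end{itemize}
Finally, the Cauchy-Schwarz inequality $(\sum nP_nt^n)^2\leq(\sum P_nt^n)(\sum n^2P_nt^n)$ says that $tE\leq PP'$. Hence $D\geq(1-t/2)E$.

\paragraph{The bound on $U$.}
By \eqref{Eq:Identities}, $\Gamma'=a'^2+a^2/r^2+k^2a^2-\varphi'^2-j^2\varphi^2$, and $\Gamma(0)=\Gamma'(0)=0$. Differentiating with \eqref{Eq:ODE} gives
\[\Gamma''=\frac{(a'-a/r)^2-\varphi'^2}{r^2}=(1-t)P''^2-f'^2.\]
This expression increases with $\alpha$ and decreases with $\beta$. Inserting the extreme values from \eqref{Eq:Enclosure}, we find
\[\tfrac13t^2-\tfrac83t^3-\tfrac{28}9t^4-t^5\leq\Gamma''(t)-t\leq2t^2-t^3-4t^4-\tfrac{49}{16}t^5.\]
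In particular, $-7s^3\leq\Gamma''(s)-s\leq2s^2$ on $[0,1]$. By Taylor's formula and \eqref{Eq:23},
\[U(t)=4\int_0^t(t_0-s)\Gamma''(s)\,ds,\qquad t_0:=t-\frac{P(t)}{2P'(t)}\in\Big[\frac{3t}4,\frac{5t}6\Big].\]
The term $s$ in $\Gamma''$ contributes $2t_0t^2-\frac43t^3\in[\frac16t^3,\frac13t^3]$. Splitting the remaining integral at $t_0$ gives
\begin{align*}
U&\leq\frac{t^3}3+\frac23t_0^4+28\int_{3t/4}^t\Big(s-\frac{3t}4\Big)s^3ds\leq\frac{t^3}3+\frac{t^4}3+\frac{7t^5}{10},\\
-U&\leq\frac75t_0^5+8\int_{3t/4}^t\Big(s-\frac{3t}4\Big)s^2ds\leq\frac{t^4}4+\frac{7t^5}{10}.
\end{align*}
Consequently
\[tE-|U|\geq t^3\Big(\frac16+\frac t3-\frac9{20}t^2\Big)\geq0\qquad\text{on }[0,1].\]
This is the last bound in \eqref{Eq:Goals}, and the lemma is proved.\qed

\end{document}
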